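\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newcommand{\real}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\risk}{{\cal R}}
\newcommand{\dv}{\mathop{\rm div}}
\allowdisplaybreaks

\title{Superharmonic priors applied to admissible minimax estimation under arbitrary spherical noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the estimation of a location vector in dimension $d\geq 3$ under quadratic loss. We prove that the Bayes estimator associated with Stein's harmonic prior $|\theta|^{2-d}$ is minimax for every spherically symmetric noise with finite variance, and that it is admissible whenever the noise has a density. This gives an explicit admissible improvement on the observation in each of these models, whereas earlier results required shape or moment conditions. Minimaxity holds in fact for all priors $(a^2+|\theta|^2)^{-b/2}$ with $0<b\leq d-2$, but it fails for general superharmonic priors. The proof uses integration by parts on spheres and a new domination criterion involving truncated second moments of the noise.
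\end{abstract}

\section{Introduction}

Let $X=\theta+Z$ be an observation of $\theta\in\real^d$, where the noise $Z$ is centered with covariance $\sigma^2{\rm I}$. Under quadratic loss, $X$ is a minimax estimator with constant risk $d\sigma^2$. For Gaussian $Z$ and $d\geq 3$, James and Stein \cite{js} and Baranchik \cite{baranchik} obtained a smaller risk with estimators of the form
\begin{equation}\label{shr}
\delta(X)=\left(1-\frac{S(|X|)}{|X|^2}\right)X .
\end{equation}

Stein \cite{stein} explained this improvement by Gaussian integration by parts, which gives
\begin{equation}\label{sure}
\E\big[|X+\sigma^2\nabla\log m(X)-\theta|^2\big]
=d\sigma^2+4\sigma^4\,\E\left[\frac{\Delta\sqrt m(X)}{\sqrt m(X)}\right].
\end{equation}
When $m$ is the marginal density of $X$ under a prior $\pi$, the estimator in \eqref{sure} is the Bayes estimator. It is therefore minimax as soon as $\pi$ is superharmonic. For the harmonic prior $\pi(\theta)=|\theta|^{2-d}$ it is also admissible, by Brown's theorem \cite{brown71}. See \cite{bsg}, \cite{roshka} for recent developments in the Gaussian case.

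The inadmissibility of $X$ does not depend on normality, cf. Brown \cite{brown66}. Since Strawderman \cite{straw}, a standing problem has been to find Bayes minimax estimators, and if possible admissible ones, when $Z$ is only spherically symmetric, cf. Chapter~5 of \cite{fsw}. Solutions are known for certain scale mixtures of Gaussian laws \cite{straw}, \cite{maruyama}, \cite{fks}. Fourdrinier and Strawderman \cite{fs} proved minimaxity for a class of priors which contains
\begin{equation}\label{prior}
\pi_{a,b}(\theta)=(a^2+|\theta|^2)^{-b/2},\qquad a\geq 0,\quad 0<b\leq d-2,
\end{equation}
under additional conditions on the density of $Z$. Maruyama and Takemura \cite{mt} computed the Bayes estimator for the harmonic prior. They proved its admissibility under a pointwise decay condition on the density, and its minimaxity under shape and moment conditions.

The obstacle can be seen on \eqref{shr}. The domination criteria of \cite{straw}, \cite{bs78}, \cite{brandwein} bound $S$ by a constant no larger than $2/\E[|Z|^{-2}]$, and that of Berger \cite{berger} involves the infimum of a ratio of densities. For the harmonic prior, however, $S$ increases to $(d-2)\sigma^2$, cf. \cite{mt}, and this limit can exceed those bounds by an arbitrary factor.

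Here we remove these restrictions. For $d\geq3$ and \emph{every} nondegenerate spherically symmetric $Z$ with finite variance, we show that the Bayes estimator $\delta_{a,b}$ associated with \eqref{prior} satisfies
\begin{equation}\label{mainineq}
\E\big[|\delta_{a,b}(X)-\theta|^2\big]<d\sigma^2,\qquad\theta\in\real^d,
\end{equation}
and that $\delta_{a,d-2}$ is admissible if $Z$ has a density, see Propositions~\ref{main} and~\ref{adm}. For the harmonic prior the estimator is \eqref{shr} with
\begin{equation}\label{harm}
S(r)=\frac{d-2}{d}\,
\frac{\E\big[\min(r,|Z|)^2\max(r,|Z|)^{2-d}\big]}{\E\big[\max(r,|Z|)^{2-d}\big]} .
\end{equation}
The variance assumption only says that $X$ has finite risk.

Our starting point is the method of Privault and R\'eveillac \cite{pr}. They carried Stein's argument to the drift of a Gaussian process by applying the integration by parts formula of the noise at hand, in their case that of the Malliavin calculus, to superharmonic functionals. We do the same with the formula of the uniform measure on a sphere. The two terms which combine into $\Delta\sqrt m/\sqrt m$ in \eqref{sure} are then integrated against different measures, and they can no longer be compared pointwise. We compare them on each level set of $S$, using a second independent copy of the noise. This yields the criterion
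\begin{equation}\label{crit}
S\mbox{ nondecreasing},\qquad 0\leq S(r)\leq\frac{d-2}{d}\,\E\big[\min(r,|Z|)^2\big],\quad r\geq0,
\end{equation}
and the superharmonicity of the prior leads to a bound of exactly this form.

Section~\ref{s2} recalls the form of Bayes estimators and the minimaxity of $X$. Section~\ref{s3} contains the integration by parts formula, and shows that superharmonicity alone does not imply minimaxity. The criterion \eqref{crit} is established in Section~\ref{s4} and applied to the priors \eqref{prior} in Section~\ref{s5}. Admissibility is proved in Section~\ref{s6}. In Section~\ref{s7} we evaluate the gain and give examples. Two elementary inequalities on the sphere are left to the Appendix.

\section*{Notation}

Throughout, $d\geq3$. The variables $U$ and $V$ are uniform on the unit sphere and on the unit ball of $\real^d$ respectively, and $R\geq0$ is independent of them. We let
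$$
Z=RU,\qquad \sigma^2=\frac{\E[R^2]}{d}\in(0,\infty),\qquad
\risk(\theta,\delta)=\E\big[|\delta(\theta+Z)-\theta|^2\big],
$$
and
$$
\kappa=\frac{d-2}{d},\qquad h(s)=\min(1,s^2).
$$
An estimator $\delta$ is called superefficient if $\risk(\theta,\delta)<d\sigma^2$ for all $\theta$. We fix a unit vector $e$ and write $U_1=\langle e,U\rangle$. This variable has variance $1/d$, and its density on $[-1,1]$ is proportional to $(1-u^2)^{(d-3)/2}$.

Two standard facts will be used repeatedly. The spherical means of a superharmonic function are nonincreasing in the radius. Two nondecreasing functions of a real random variable have nonnegative covariance, which we refer to as the association inequality.

\section{Bayes estimators}\label{s2}

Let $\pi$ be a prior density, possibly with infinite mass. Since $Z$ and $-Z$ have the same law, for nonnegative measurable $\varphi$ we have
\begin{equation}\label{fub}
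\int\E[\varphi(\theta,\theta+Z)]\pi(\theta)d\theta=\int\E[\varphi(x+Z,x)\pi(x+Z)]dx .
\end{equation}
Hence the marginal density of $X$ and the (generalized) Bayes estimator are
\begin{equation}\label{bayes}
m(x)=\E[\pi(x+Z)],\qquad\delta_\pi(x)=x+\frac{\E[Z\pi(x+Z)]}{m(x)} .
\end{equation}
These formulas do not require $Z$ to have a density. The following classical fact shows that superefficient estimators are minimax.

\begin{prop}\label{mmx}
We have $\inf_\delta\sup_\theta\risk(\theta,\delta)=d\sigma^2$.
\end{prop}
\begin{proof}
The estimator $X$ has risk $d\sigma^2$. Conversely, if $\theta$ is uniform on the ball of radius $n$, the Bayes risk is $d\sigma^2-\|\E[Z\mid X]\|_{L^2}^2$. Let $Z_L=Z1_{\{R\leq L\}}$. By symmetry $\E[Z_L\mid X]=0$ on $\{|X|\leq n-L\}$, so that
$$
\|\E[Z\mid X]\|_{L^2}\leq L\,\P(|X|>n-L)^{1/2}+\|Z-Z_L\|_{L^2}.
$$
It remains to let $n$, and then $L$, tend to infinity.
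\end{proof}

\section{Integration by parts on spheres}\label{s3}

The next identity was used for shrinkage estimation by Brandwein and Strawderman \cite{bs91}.

\begin{lemma}\label{ibp}
If the vector field $g$ is Lipschitz on the closed ball with center $x$ and radius $s>0$, then
$$
\E[\langle sU,g(x+sU)\rangle]=\frac{s^2}{d}\,\E[\dv g(x+sV)].
$$
\end{lemma}
\begin{proof}
Apply the divergence theorem, noting that the volume of the ball is $s/d$ times the area of its boundary.
\end{proof}

For Lipschitz $g$ this gives the risk identity
\begin{equation}\label{risk}
\risk(\theta,X+g(X))=d\sigma^2+\E\big[|g(\theta+RU)|^2\big]+\frac2d\,\E\big[R^2\dv g(\theta+RV)\big].
\end{equation}
Likewise, for a positive bounded prior with bounded continuous gradient,
$$
\delta_\pi(x)=x+\sigma^2\frac{\nabla m^*(x)}{m(x)},\qquad
m^*(x)=\frac{\E[R^2\pi(x+RV)]}{d\sigma^2}.
$$
Here $m^*$ is the marginal density for the zero-bias transform of $Z$, cf. \cite{fgrs}. For Gaussian noise $m^*=m$ and we recover \eqref{sure}. Otherwise Stein's conclusion may fail, even where the estimator is a logarithmic gradient.

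\begin{prop}\label{counter}
If $R$ is bounded, there is a positive, bounded, continuous superharmonic prior whose Bayes estimator is not minimax.
\end{prop}
\begin{proof}
By scaling we may assume $R\leq1$. Choose $j\geq1$ with $\sigma^2>2/(d+2j-2)$, let $H(x)={\rm Re}\,(x_1+ix_2)^j$, and define
$$
\pi(x)=\begin{cases}1+\varepsilon H(x),&|x|\leq3,\\
(3/|x|)^{d-2}\big(1+\varepsilon H(9x/|x|^2)\big),&|x|>3.\end{cases}
$$
This function is continuous, and harmonic off the sphere $\{|x|=3\}$. Across that sphere its radial derivative jumps by $-(d-2+(d-2+2j)\varepsilon H)/3$. It is thus positive and superharmonic for small $\varepsilon$.

For $|x|<2$, Lemma~\ref{ibp} and the mean value property give $\delta_\pi(x)=x+g(x)$ with $g=\sigma^2\nabla\log\pi$, and $\dv g=-\sigma^2|\nabla\log\pi|^2$. At $\theta=0$ only the values of $g$ on the unit ball enter \eqref{risk}, and we get
$$
\risk(0,\delta_\pi)-d\sigma^2
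=\varepsilon^2\sigma^2\E\big[|\nabla H(U)|^2\big]
\left(\sigma^2\E[R^{2j-2}]-\frac{2\E[R^{2j}]}{d+2j-2}\right)+o(\varepsilon^2).
$$
This is positive for small $\varepsilon>0$.
\end{proof}

\section{Superefficient location estimators}\label{s4}

We now prove that \eqref{crit} is sufficient for minimaxity. The proof rests on the following lemma, which concerns a single sphere and is proved in the Appendix.

\begin{lemma}\label{sph}
Let $\rho_s=|e+sU|$ and $Y_s=1+(s^2-1)/\rho_s^2$.
\begin{itemize}
\item[(i)] For $s>0$ and $0<u<1$ we have
$$
J(s,u):=\E\big[Y_s1_{\{\rho_s>u\}}\big]>\max(\kappa,1/2)\,h(s).
$$
\item[(ii)] For $s,s'\geq0$ we have
$$
\E[h(s'/\rho_s)]\leq\begin{cases}h(s'),&d\geq4,\\ h(s')+h(s)/2,&d=3.\end{cases}
$$
\end{itemize}
\end{lemma}

Writing a difference of risks as an integral with respect to $dS$, as we do next, is in the spirit of Kubokawa \cite{kubokawa}. Here it is important to expand only one of the two factors of $S^2$.

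\begin{prop}\label{dom}
Domination criterion. Let $S$ be continuous and satisfy \eqref{crit}. Then the estimator \eqref{shr}, with $\delta(0)=0$, is minimax. If moreover $S>0$ on $(0,\infty)$, it is superefficient.
\end{prop}
\begin{proof}
Let $t=|\theta|$ and $\rho=|X|$, and on $\{\rho>0\}$ let
$$
Y=\frac{2\langle X,Z\rangle}{\rho^2}=1+\frac{R^2-t^2}{\rho^2}.
$$
Expanding the square gives
\begin{equation}\label{diff}
\risk(\theta,\delta)-d\sigma^2=\E\left[S(\rho)\left(\frac{S(\rho)}{\rho^2}-Y\right)1_{\{\rho>0\}}\right].
\end{equation}
Since $S(r)\leq\min(r^2,d\sigma^2)$, we have
\begin{equation}\label{bdd}
S(r)/r\leq\sigma\sqrt d,\qquad r>0,
\end{equation}
so both terms in \eqref{diff} are integrable. From $S(\rho)=\int_0^\infty1_{\{u<\rho\}}dS(u)$ and Fubini's theorem,
\begin{equation}\label{layer}
\risk(\theta,\delta)-d\sigma^2=\int_0^\infty\Phi(u)dS(u),\qquad
\Phi(u)=\E\left[\left(\frac{S(\rho)}{\rho^2}-Y\right)1_{\{\rho>u\}}\right].
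\end{equation}
If $R'$ is a copy of $R$ independent of $(R,U)$, then \eqref{crit} implies
\begin{equation}\label{copy}
\Phi(u)\leq\kappa\,\E\big[h(R'/\rho)1_{\{\rho>u\}}\big]-\E\big[Y1_{\{\rho>u\}}\big],\qquad u>0.
\end{equation}

Assume first that $u\geq t$. The ball $\{|x|\leq u\}$ is convex and contains $\theta$, hence $\P(\rho>u\mid R)$ is nondecreasing in $R$. By the association inequality,
$$
\E\big[h(R'/\rho)1_{\{\rho>u\}}\big]\leq\E[h(R/u)]\,\P(\rho>u)\leq\E\big[h(R/u)1_{\{\rho>u\}}\big].
$$
On $\{\rho>u\}$ we have $Y\geq1$ if $R\geq t$, and $Y\geq1-(t^2-R^2)/u^2\geq R^2/u^2$ if $R<t$. In both cases $Y\geq h(R/u)$, and therefore
\begin{equation}\label{outer}
\Phi(u)\leq-(1-\kappa)\,\E\big[h(R/u)1_{\{\rho>u\}}\big]\leq0 .
\end{equation}

Assume next that $0<u<t$, and take $\theta=te$ by rotation invariance. Then $\rho=t\rho_{R/t}$ and $Y=Y_{R/t}$. Since $R$ and $R'$ have the same law, Lemma~\ref{sph}(ii) gives
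$$
\kappa\,\E[h(R'/\rho)]\leq\max(\kappa,1/2)\,\E[h(R/t)],
$$
where for $d=3$ we used $3\kappa/2=1/2$. As $Y_0=0=h(0)$ and $\P(R>0)>0$, Lemma~\ref{sph}(i) shows that the right-hand side is strictly smaller than $\E[Y1_{\{\rho>u\}}]$. Thus $\Phi(u)<0$ by \eqref{copy}.

Minimaxity now follows from \eqref{layer} and Proposition~\ref{mmx}. Moreover $\Phi<0$ on some interval $(0,\varepsilon)$, by the second case if $t>0$ and by \eqref{outer} if $t=0$. When $S(\varepsilon)>0$, the integral in \eqref{layer} is therefore negative.
\end{proof}

\section{Superharmonic priors}\label{s5}

The priors \eqref{prior} are superharmonic. Indeed, for $a>0$,
$$
\Delta\pi_{a,b}(x)=-b\,(a^2+|x|^2)^{-b/2-2}\big(da^2+(d-2-b)|x|^2\big)\leq0,
$$
and $\pi_{0,b}$ is their increasing limit as $a\downarrow0$. We check in this section that their Bayes estimators satisfy \eqref{crit}. For later use, the first computations are made for all $0<b<d-1$.

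\subsubsection*{Spherical means}

Let $\gamma=(d-2-b)/2$, and let $B$ have the beta density proportional to $y^{b/2-1}(1-y)^\gamma$ on $(0,1)$. With $(z)_k=z(z+1)\cdots(z+k-1)$, its moments are $\E[B^k]=(b/2)_k/(d/2)_k$.

\begin{lemma}\label{beta}
For $0<b<d-1$ and $0\leq s\leq1$ we have
\begin{align*}
w(s)&:=\E\big[|e+sU|^{-b}\big]=\E\big[(1-s^2B)^\gamma\big],\\
v(s)&:=-\E\big[sU_1|e+sU|^{-b}\big]=s^2\,\E\big[B(1-s^2B)^\gamma\big].
\end{align*}
\end{lemma}
\begin{proof}
We have $\Delta^k|x|^{-b}=4^k(b/2)_k(-\gamma)_k|x|^{-b-2k}$. Pizzetti's expansion
$$
\E[\varphi(x+sU)]=\sum_{k\geq0}\frac{s^{2k}\Delta^k\varphi(x)}{4^kk!(d/2)_k},
$$
valid for real analytic $\varphi$ and small $s$, then gives
$$
\E\big[|re+sU|^{-b}\big]=\sum_{k\geq0}\frac{(-\gamma)_k}{k!}\E[B^k]\,s^{2k}r^{-b-2k}.
$$
At $r=1$ this is the binomial series for $\E[(1-s^2B)^\gamma]$. Replacing $U$ by $V$ multiplies the $k$-th term by $d/(d+2k)$. Hence, by Lemma~\ref{ibp} with $g(x)=|x|^{-b}e$,
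$$
v(s)=-\frac{s^2}{d}\,\frac{\partial}{\partial r}\E\big[|re+sV|^{-b}\big]_{|r=1}
=s^2\sum_{k\geq0}\frac{(-\gamma)_k}{k!}\E[B^{k+1}]s^{2k}.
$$
Both identities extend to $s<1$ by analyticity. We may finally let $s\uparrow1$, using monotone convergence on the right. On the left we use $|e+sU|^2\geq s|e+U|^2$ and $\E[|e+U|^{-b}]<\infty$.
\end{proof}

For $r>0$ and $\tau\geq0$ define
$$
A(r,\tau)=\E[\pi_{a,b}(re+\tau U)],\qquad
T(r,\tau)=-\frac{\E[r\tau U_1\pi_{a,b}(re+\tau U)]}{A(r,\tau)} .
$$
By \eqref{bayes} and rotation invariance, $\delta_{a,b}$ has the form \eqref{shr} with
\begin{equation}\label{S}
S(r)=\frac{\E[T(r,R)A(r,R)]}{\E[A(r,R)]},\qquad r>0,
\end{equation}
and we set $\delta_{a,b}(0)=0$. Let $y_1\leq y_2$ be the roots of
\begin{equation}\label{roots}
(y-r^2)(y-\tau^2)=a^2y .
\end{equation}
They satisfy $0\leq y_1\leq\min(r,\tau)^2\leq\max(r,\tau)^2\leq y_2$ and $y_1y_2=r^2\tau^2$. Put
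$$
q=y_1+y_2=a^2+r^2+\tau^2,\qquad s=\sqrt{y_1/y_2},\qquad\eta=\frac{2r\tau}{q}=\frac{2s}{1+s^2}.
$$
Then
\begin{equation}\label{W}
W:=a^2+|re+\tau U|^2=q(1+\eta U_1)=y_2|e+sU|^2,
\end{equation}
and Lemma~\ref{beta} yields
\begin{equation}\label{AT}
A=y_2^{-b/2}w(s),\qquad T=y_2\frac{v(s)}{w(s)}=y_1\beta(s),\qquad
\beta(s):=\frac{\E[B(1-s^2B)^\gamma]}{\E[(1-s^2B)^\gamma]}.
\end{equation}
For $a=0$ and $b=d-2$ we have $w=1$ and $\beta=\kappa$, so \eqref{S} becomes \eqref{harm}. This is equivalent to the formula in \cite{mt}.

\subsubsection*{Monotonicity}

\begin{lemma}\label{mono}
Let $a\geq0$ and $0<b\leq d-2$.
\begin{itemize}
\item[(i)] $T$ is nondecreasing in each variable, and $0\leq T(r,\tau)\leq(b/d)\min(r,\tau)^2$.
\item[(ii)] For $r<r'$, the ratio $A(r',\tau)/A(r,\tau)$ is nondecreasing in $\tau$.
\end{itemize}
\end{lemma}
\begin{proof}
By dominated convergence it suffices to consider $a>0$ and $\tau>0$. Then $r^2$ and $\tau^2$ lie strictly between $y_1$ and $y_2$, and $0<s<1$.

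(i) Since $\gamma\geq0$, for $s<s'$ the ratio $(1-s'^2B)^\gamma/(1-s^2B)^\gamma$ is nonincreasing in $B$. By the association inequality $\beta$ is nonincreasing, so $\beta\leq\beta(0)=b/d$. This proves the bound on $T$, and shows that $T=y_1\beta(s)$ is nondecreasing in $y_2$ for fixed $y_1$. Next,
$$
\frac{v(s)}{w(s)}=s\,\frac{\E[-U_1(1+\eta U_1)^{-b/2}]}{\E[(1+\eta U_1)^{-b/2}]} .
$$
The last fraction vanishes at $\eta=0$. It is nondecreasing in $\eta$, because $(1+\eta'u)/(1+\eta u)$ increases with $u$ when $\eta<\eta'$. Hence $T=y_2v(s)/w(s)$ is nondecreasing in $y_1$ for fixed $y_2$. Finally, \eqref{roots} gives
$$
\frac{\partial y_i}{\partial(r^2)}=\frac{y_i-\tau^2}{2y_i-y_1-y_2}>0,\qquad i=1,2,
$$
and the same holds with $r$ and $\tau$ exchanged.

(ii) Let $\zeta=a^2+\tau^2-r^2$. Since $r\partial_rW=W-\zeta$, we have
$$
r\partial_r\log A=\frac b2(\Xi-1),\qquad\Xi:=\zeta\,\frac{\E[W^{-b/2-1}]}{\E[W^{-b/2}]} ,
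$$
and we need to show that $\Xi$ is nondecreasing in $\tau$. Note that $y_2(1-s^2)=y_2-y_1=(\zeta^2+4a^2r^2)^{1/2}$. The two expressions for $W$ in \eqref{W} thus give
\begin{equation}\label{Xi}
\Xi=\frac{\zeta}{\zeta+2r^2}\,\Gamma(\eta)=\frac{\zeta}{\sqrt{\zeta^2+4a^2r^2}}\,\Lambda(s),
\end{equation}
where, with $G(\eta)=\E[(1+\eta U_1)^{-b/2}]$,
\begin{align*}
\Gamma(\eta)&=\frac{\E[(1+\eta U_1)^{-b/2-1}]}{G(\eta)}=1+\frac2b\,\frac{\eta G'(\eta)}{G(\eta)},\\
\Lambda(s)&=(1-s^2)\frac{\E[|e+sU|^{-b-2}]}{w(s)}=1+\frac2b\,\frac{sw'(s)}{w(s)} .
\end{align*}
Both functions are positive. The Taylor coefficients of $G$ are nonnegative, so $\log G$ is convex in $\log\eta$ and $\Gamma$ is nondecreasing. By Lemma~\ref{beta}, $w(s)$ is proportional to
$$
\int_0^1(1-s^2y)^\gamma(1-y)^\gamma y^{b/2}\,d\log y ,
$$
whose integrand is log-concave in $(\log s,\log y)$. Marginals of log-concave functions are log-concave \cite{prekopa}, so $\log w$ is concave in $\log s$ and $\Lambda$ is nonincreasing.

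Both fractions in \eqref{Xi} increase with $\tau$ and have the sign of $\zeta$. The quantities $\eta$ and $s$ increase with $\tau$ when $\tau^2\leq r^2+a^2$, and decrease afterwards. There are thus three ranges.
\begin{itemize}
\item If $\tau^2\leq r^2-a^2$, the second form in \eqref{Xi} shows that $-\Xi$ is a product of nonnegative nonincreasing functions of $\tau$.
\item If $r^2-a^2\leq\tau^2\leq r^2+a^2$, the first form shows that $\Xi$ is a product of nonnegative nondecreasing functions of $\tau$.
\item If $\tau^2\geq r^2+a^2$, the second form shows the same.
\end{itemize}
In each range $\Xi$ is nondecreasing.
\end{proof}

\subsubsection*{Minimaxity}

We can now prove \eqref{mainineq}.

\begin{prop}\label{main}
Bayes minimax estimators. Let $d\geq3$, and let $Z$ be any spherically symmetric random vector with $0<\E[|Z|^2]<\infty$. For all $a\geq0$ and $0<b\leq d-2$, the Bayes estimator $\delta_{a,b}$ is superefficient, and hence minimax.
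\end{prop}
\begin{proof}
By \eqref{S} and \eqref{AT}, $S$ is positive and continuous on $(0,\infty)$. For $r<r'$, Lemma~\ref{mono} and the association inequality, applied to the law of $R$ weighted by $A(r,R)$, give
$$
S(r')\geq\frac{\E[T(r,R)A(r',R)]}{\E[A(r',R)]}\geq S(r).
$$
Since $\pi_{a,b}$ is superharmonic, $A(r,\tau)$ is nonincreasing in $\tau$. By Lemma~\ref{mono}(i) and the association inequality again,
$$
S(r)\leq\frac bd\,\frac{\E[\min(r,R)^2A(r,R)]}{\E[A(r,R)]}\leq\kappa\,\E[\min(r,R)^2].
$$
In particular $S(0+)=0$, and Proposition~\ref{dom} applies.
\end{proof}

The upper limit $d-2$ on the exponent cannot be raised by a fixed amount.

\begin{prop}
Let $0<\lambda<1$ and $b=d-2+\lambda$. For all sufficiently large $d$, there is a bounded spherically symmetric noise for which $\delta_{0,b}$ is not minimax.
\end{prop}
\begin{proof}
Here $\gamma=-\lambda/2$, and $N:=\E[B(1-B)^\gamma]$ is finite. Since $\E[1-B]=(2-\lambda)/d$ tends to $0$, we have $N>1$ for large $d$. Take $\P(R=1)=\varepsilon=1-\P(R=0)$. By \eqref{AT}, $r^bT(r,1)A(r,1)\leq N$, with equality at $r=1$. Hence $S\leq\varepsilon N/(1-\varepsilon)$ and $S(1)=\varepsilon N+o(\varepsilon)$. For $|\theta|=1$ we have $Y=R$ in \eqref{diff}, so that
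$$
\risk(\theta,\delta_{0,b})-d\sigma^2\geq(1-\varepsilon)S(1)^2-\frac{\varepsilon^2N}{1-\varepsilon}
=\varepsilon^2(N^2-N)+o(\varepsilon^2),
$$
which is positive for small $\varepsilon$.
\end{proof}

\section{Admissibility}\label{s6}

In this section $\pi=\pi_{a,d-2}$, $\delta_\pi(x)=x+g(x)$ and $r=|x|$. The positive constants $c$ and $C$ depend only on $a$, $d$ and the law of $R$. We use Blyth's method \cite{blyth}. As in the two-dimensional argument of Joshi \cite{joshi}, it will be enough that the differences of Bayes risks remain bounded. Let
$$
k_n(x)=(1+|x|/n)^{-3},\qquad\pi_n=k_n\pi,\qquad m_n(x)=\E[\pi_n(x+Z)],
$$
so that $\int\pi_n\leq Cn^2$ and $m_n\uparrow m\leq r^{2-d}$. Define also
$$
\psi_n(x)=\E\big[(Z-g(x))\pi_n(x+Z)\big],\qquad x\neq0.
$$
The exponent $3$ in $k_n$ is chosen so that the next lemma needs no more than a second moment.

\begin{lemma}\label{energy}
For all $n\geq1$ such that $\P(R\leq n/2)\geq1/2$, we have
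$$
\int\frac{|\psi_n(x)|^2}{m_n(x)}dx\leq C .
$$
\end{lemma}
\begin{proof}
On $\{R\leq n/2\}$ we have $k_n(x+Z)\geq ck_n(x)$. Since $A(r,\cdot)$ is nonincreasing, the association inequality gives
\begin{equation}\label{low}
m_n(x)\geq ck_n(x)\,\E\big[A(r,R)1_{\{R\leq n/2\}}\big]\geq ck_n(x)m(x).
\end{equation}
The first inequality also shows that
\begin{equation}\label{low2}
m_n(x)\geq cn^3r^{-d-1},\qquad r>n .
\end{equation}
By \eqref{bayes} we have $\E[(Z-g(x))\pi(x+Z)]=0$, hence
$$
\psi_n(x)=\E\big[(Z-g(x))(k_n(x+Z)-k_n(x))\pi(x+Z)\big].
$$
Let $\Omega_x=\{n+|x+Z|<(n+r)/2\}$, and denote by $\psi_{n,1}$ and $\psi_{n,2}$ the contributions of $\Omega_x^c$ and $\Omega_x$ to this expectation. Recall that $g$ is bounded, by \eqref{bdd}.

On $\Omega_x^c$ the mean value theorem gives $|k_n(x+Z)-k_n(x)|\leq48k_n(x)R/(n+r)$. By the association inequality,
$$
|\psi_{n,1}(x)|\leq\frac{Ck_n(x)}{n+r}\,\E[(R+R^2)A(r,R)]\leq\frac{Ck_n(x)m(x)}{n+r}.
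$$
With \eqref{low} this yields
$$
\int\frac{|\psi_{n,1}|^2}{m_n}dx\leq C\int_0^\infty\frac{n^3r}{(n+r)^5}dr\leq C .
$$

On $\Omega_x$ we have $r>n$, $r/2<R<3r/2$ and $k_n(x)\leq k_n(x+Z)$. Thus
$$
|\psi_{n,2}(x)|\leq Cr\mu_n(x),\qquad\mu_n(x):=\E\big[\pi_n(x+Z)1_{\Omega_x}\big].
$$
For $\tau>r/2$ we have $|re+\tau U|^2=(r-\tau)^2+r\tau|e+U|^2\geq r^2|e+U|^2/4$. Moreover the density of $|e+U|$ at $y$ is at most $Cy^{d-2}$. Therefore
$$
\E[\pi_n(re+\tau U)]\leq C\int_0^\infty(ry)^{2-d}\left(1+\frac{ry}{2n}\right)^{-3}y^{d-2}dy\leq Cnr^{1-d}.
$$
Since $\P(R>r/2)\leq Cr^{-2}$, we obtain $\mu_n(x)\leq Cnr^{-d-1}1_{\{r>n\}}$, and $\mu_n/m_n\leq Cn^{-2}$ by \eqref{low2}. As $r<2R$ on $\Omega_x$, it follows that
$$
\int\frac{|\psi_{n,2}|^2}{m_n}dx\leq\frac{C}{n^2}\int r^2\mu_n(x)dx
\leq\frac{C}{n^2}\,\E\left[R^2\int\pi_n(x+Z)dx\right]\leq C .
$$
\end{proof}

\begin{prop}\label{adm}
Admissible minimax estimators. Under the assumptions of Proposition~\ref{main}, any estimator whose risk is nowhere larger than that of $\delta_{a,d-2}$ equals $\delta_{a,d-2}$ Lebesgue almost everywhere. In particular, if $Z$ has a density then $\delta_{a,d-2}$ is admissible and minimax.
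\end{prop}
\begin{proof}
Write such an estimator as $\delta_\pi+\xi$. Both risks are bounded and $\pi_n$ is integrable, so $\int|\xi|^2m_n<\infty$. Integrating the difference of risks against $\pi_n$ and using \eqref{fub}, we get
\begin{equation}\label{bl}
\int|\xi|^2m_n\,dx\leq2\int\langle\xi,\psi_n\rangle dx .
\end{equation}
By the Cauchy-Schwarz inequality and Lemma~\ref{energy}, the left-hand side is bounded in $n$. Hence $\xi\sqrt m\in L^2(dx)$ by monotone convergence.

Since $m_n\leq m$, the sequence $\psi_n/\sqrt m$ is bounded in $L^2(dx)$. By dominated convergence and \eqref{bayes} it tends to $0$ at every $x\neq0$, and so it tends weakly to $0$. The right-hand side of \eqref{bl} therefore tends to $0$. This gives $\int|\xi|^2m\,dx=0$, and $\xi=0$ almost everywhere because $m>0$.
\end{proof}

The density assumption cannot be omitted from the last statement. If $R=1$, setting $\delta=\theta_0$ on the unit sphere centered at $\theta_0$ reduces the risk at $\theta_0$ to zero and leaves it unchanged elsewhere.

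\section{Applications}\label{s7}

We first show that, for large $|\theta|$, the harmonic prior always achieves the gain that the James-Stein estimator has under Gaussian noise of the same variance.

\begin{prop}
We have
$$
\lim_{|\theta|\to\infty}|\theta|^2\big(d\sigma^2-\risk(\theta,\delta_{0,d-2})\big)=(d-2)^2\sigma^4 .
$$
\end{prop}
\begin{proof}
Let $D(r)=\E[(r/\max(r,R))^{d-2}]$. From \eqref{harm} we get $S(\infty)=(d-2)\sigma^2$ and, almost everywhere,
$$
(SD)'=r^2D',\qquad rD'(r)=(d-2)\E\big[(r/R)^{d-2}1_{\{R>r\}}\big].
$$
Consequently
$$
0\leq rS'(r)\leq(d-2)\min\left(r^2,\frac{\E[R^21_{\{R>r\}}]}{D(r)}\right).
$$
The field $g(x)=-S(|x|)x/|x|^2$ is thus Lipschitz, and $\dv g(x)=-L(|x|)/|x|^2$, where $L=(d-2)S+rS'$ is bounded and tends to $(d-2)^2\sigma^2$ at infinity.

Let $t=|\theta|$. The quantity $t^2\E[|\theta+\tau V|^{-2}]$ is at most $4$ if $\tau\leq t/2$, and at most $4\E[|V|^{-2}]$ otherwise. By dominated convergence,
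$$
\frac{2t^2}{d}\,\E[R^2\dv g(\theta+RV)]\longrightarrow-2(d-2)^2\sigma^4 .
$$
Also $t^2\E[|g(X)|^2]\to(d-2)^2\sigma^4$. Indeed, dominated convergence applies on $\{R\leq t/2\}$, while $g$ is bounded and $t^2\P(R>t/2)\to0$. We conclude by \eqref{risk}.
\end{proof}

\subsubsection*{Examples}

For the uniform law on the unit sphere, \eqref{harm} gives $S(r)=\kappa\min(1,r^2)$. The risk at the origin is $4/d^2$, against $1$ for $X$.

For the Student law with $\nu>2$ degrees of freedom,
$$
S(r)=\frac{\int_0^ry^{d-1}(\nu+y^2)^{-(\nu+d-2)/2}dy}{\int_0^ry^{d-3}(\nu+y^2)^{-(\nu+d-2)/2}dy},
\qquad S(\infty)\,\E[R^{-2}]=\frac{\nu}{\nu-2}.
$$
The classical bound $S\leq2/\E[R^{-2}]$ thus fails for $2<\nu<4$. For the contaminated Gaussian law $(1-\varepsilon){\cal N}(0,{\rm I})+\varepsilon{\cal N}(0,\tau^2{\rm I})$ the same product equals $(1-\varepsilon+\varepsilon\tau^2)(1-\varepsilon+\varepsilon\tau^{-2})$, which is unbounded in $\tau$. In both models the estimator is admissible and minimax for all these values of the parameters.

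\subsubsection*{Linear models and concave losses}

In the canonical form of a linear model one observes $(\theta+Z,Z')$, where $(Z,Z')$ has a known spherically symmetric law on $\real^{d+k}$. Given the residual vector $Z'$, the law of $Z$ is again spherically symmetric. Applying Proposition~\ref{main} conditionally shows that, when the variance is positive and finite, the Bayes estimator for $\pi_{a,b}$ improves on the least squares estimator.

Finally, consider a loss $\ell(|\delta-\theta|^2)$, where $\ell\geq0$ is increasing, concave, and differentiable on $(0,\infty)$. Assume that $R>0$ a.s. and that $\ell(R^2)$ and $\ell'(R^2)$ are integrable. As in \cite{bs80}, we use
$$
\ell(|\delta-\theta|^2)-\ell(R^2)\leq\ell'(R^2)\big(|\delta-\theta|^2-R^2\big).
$$
The law of $R$ weighted by $\ell'(R^2)$ has a finite second moment, since $y\ell'(y)\leq\ell(y)$. By Proposition~\ref{main}, the estimator \eqref{shr}, \eqref{harm} computed from this weighted law improves on $X$ under the loss $\ell$, in every dimension $d\geq3$.

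\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{sph}]
Note that $\rho_s^2=1+2sU_1+s^2$, so that $\{\rho_s>1\}=\{U_1>-s/2\}$. The density of $U_1$ is even and nonincreasing on $[0,1]$. Gauss's inequality for unimodal laws, $\P(|U_1|>x)\leq4\E[U_1^2]/(9x^2)$, therefore gives
\begin{equation}\label{gauss}
p(s):=\P(U_1>s/2)\leq\frac{8}{9ds^2},\qquad s>0,
\end{equation}
and clearly $p(s)<1/2$.

(i) If $s\geq1$ then $Y_s\geq1$, hence
$$
J(s,u)\geq\P(\rho_s>1)=1-p(s)>\max(1-2/d,1/2).
$$
Now let $0<s<1$. Then $Y_s$ is an increasing function of $\rho_s$, so $u\mapsto J(s,u)$ is first nondecreasing and then nonincreasing. It is thus enough to prove the inequality at $u=0$ and at $u=1$.

At $u=0$, we apply Lemma~\ref{ibp} to $g(x)=2x/|x|^2$ on the ball with center $e$ and radius $s$, and find
$$
J(s,0)=\E[Y_s]=2\kappa s^2\,\E\big[|e+sV|^{-2}\big].
$$
By Jensen's inequality the last expectation is at least $1/(1+s^2)>1/2$, so $J(s,0)>\kappa s^2$. This suffices when $d\geq4$. When $d=3$ the function $|x|^{-2}$ is subharmonic away from the origin, so the expectation is at least $1$ and $J(s,0)\geq2s^2/3>s^2/2$.

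At $u=1$, we write $Y_s=s^2+(1-s^2)(1-\rho_s^{-2})$. Since $\rho_s^2>1+2s^2$ on $\{U_1>s/2\}$,
$$
J(s,1)\geq s^2(1-p(s))+(1-s^2)\frac{2s^2}{1+2s^2}\,p(s)
=s^2\left(1-p(s)\frac{4s^2-1}{1+2s^2}\right).
$$
The last fraction is at most $1$. It is also at most $4s^2/3$, because $8s^4-8s^2+3>0$. By \eqref{gauss}, its product with $p(s)$ is less than $1/2$ and at most $32/(27d)<2/d$. This proves (i).

(ii) If $d\geq4$ then $|x|^{-2}$ is superharmonic on $\real^d$. Hence $\E[\rho_s^{-2}]\leq1$, and $\E[h(s'/\rho_s)]\leq\min(1,s'^2)$.

Let $d=3$. As $h\leq1$, we may assume $s'<1$. If $s^2\geq1/2$, we use $h(y)\leq y$ and the superharmonicity of $|x|^{-1}$ to get
$$
\E[h(s'/\rho_s)]\leq s'\,\E[\rho_s^{-1}]\leq s'\leq s'^2+\frac14\leq h(s')+\frac{h(s)}2 .
$$
If $s^2<1/2$, then since $U_1$ is uniform on $[-1,1]$,
$$
\E[\rho_s^{-2}]=\sum_{k\geq0}\frac{s^{2k}}{2k+1}
\leq1+s^2\left(\frac13+\frac1{10}+\frac1{28}+\frac19\sum_{k\geq4}2^{1-k}\right)
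=1+\frac{313}{630}s^2 .
$$
Hence $\E[h(s'/\rho_s)]\leq s'^2(1+s^2/2)\leq h(s')+h(s)/2$.
\end{proof}

\end{document}
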